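\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\D{\mathrm{D}}
\def\dif{\mathrm{d}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\sh{\mathsf{h}}
\def\sR{\mathsf{R}}
\def\eps{\varepsilon}

\title{\textsc{Weak KPZ universality for mixing noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}

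\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the weakly asymmetric growth model
\[
\partial_t h=\partial_x^2h+N^{-1/2}F(\partial_xh)+\zeta
\]
on a circle of length $N$ rescales to the KPZ equation for every stationary noise $\zeta$ which has moments of all orders and is strongly mixing at a superpolynomial rate. The function $F$ is of class $C^{2+\beta}$ with polynomial growth, and may itself be a random field. We require no symmetry of $F$ or $\zeta$, and no Gaussian, Poisson or spectral gap structure. This answers questions of Hairer--Quastel and of Hairer--Xu. The limiting coupling constant is the second Appell coefficient of $F$ w.r.t.\ the law of the linearised slope, so that an odd $F$ can have a nonlinear limit. The proof combines a pathwise renormalisation group with the comparison principle, and uses neither chaos expansions nor regularity structures.
\end{abstract}

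\section*{Introduction}

In \cite{KPZ86} Kardar, Parisi and Zhang proposed the equation
\[
\partial_t\sh=\partial_x^2\sh+a(\partial_x\sh)^2+\sigma\dot W,
\]
with $\dot W$ a space-time white noise, as a description of a randomly growing interface. The weak universality conjecture asserts that it is the scaling limit of any one-dimensional model with a smoothing mechanism, short-range fluctuations and a growth speed which depends weakly on the slope. The first theorem of this kind was proved for the exclusion process \cite{BG97}. Hairer and Quastel \cite{HQ18} then treated the model displayed in the abstract, for $F$ an even polynomial and $\zeta$ a smooth Gaussian field. They found that $a$ equals $\frac12\E F''(\Psi)$, where $\Psi$ is the stationary slope of the linear equation. Their result was extended to even $F\in C^{7+}$ by Hairer and Xu \cite{HX19}, and to even $F\in C^{2+}$ by Kong and Zhao \cite{KZ22}, still for Gaussian noise.

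Nothing in the conjecture refers to the law of the noise. Hairer and Quastel \cite[\S1.3, items 2 and 4]{HQ18} ask whether $\zeta$ can be an arbitrary stationary field with suitable integrability and mixing. They also predict that the symmetry assumptions can be dropped at the cost of a moving frame. Hairer and Xu \cite[\S1.3, item 2]{HX19} raise the question of non-Gaussian noise again for non-polynomial $F$. The difficulty is that the moments of a general function of $\Psi$ do not reduce to finitely many cumulant diagrams, while the substitutes used so far rely on Gaussian identities or on a spectral gap inequality.

In this paper we answer these questions for $F\in C^{2+\beta}$. We show that, for suitable constants $v_N$ and $C_N$, the field $N^{-1/2}h(N^2t,Nx-v_NN^2t)-C_Nt$ converges in law to the Hopf--Cole solution of
\[
\partial_t\sh=\partial_x^2\sh+\underbrace{\tfrac12\E F''(\Psi)}_{\text{second Appell coefficient}}(\partial_x\sh)^2+\underbrace{\Big(\int\E[\zeta(0)\zeta(z)]\,\dif z\Big)^{1/2}}_{\text{effective noise strength}}\dot W .
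\]
We also allow $F(p)$ to be replaced by a random field $H(t,x,p)$ correlated with $\zeta$. Section~\ref{sec:env} contains the hypotheses and an averaging estimate for local functions of the environment. In Section~\ref{sec:forces} we remove the small scales from the equation in finitely many steps. Each step changes the nonlinearity by a local term, which we bound pathwise by Taylor's formula and which the averaging estimate makes small at later scales. Only the means survive, and one of them is cancelled by the choice of frame. In Section~\ref{sec:reduction} we show that the resulting effective equation is uniformly close to that of a quadratic model, driven by the same noise mollified on an almost macroscopic scale. In Section~\ref{sec:main} we compare the solutions of the two models and prove the main result, Theorem~\ref{thm:main}, which we follow with examples. The quadratic model is handled by a Gaussian coupling, whose routine proof is given in Appendix~\ref{app:coupling}.

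\subsection*{Relation to earlier work, and outlook}

The closest result is that of Kong, Wang and Xu \cite{KWX24}, which to our knowledge is the only previous one for this model with both a non-polynomial $F$ and a non-Gaussian noise. Their noise is a smeared Poisson process, and their proof rests on its spectral gap inequality. Hairer and Shen \cite{HS17} allow a general noise with finite range of dependence, for quadratic $F$. Their cumulant method, like those of \cite{SX18,Duc21}, is designed for polynomials. Martingale methods cover general $F$ for certain Gaussian noises which are white in time and have an explicit invariant measure \cite{GP16,Yan23,Yan25}. Discrete models with small i.i.d.\ noise are treated in \cite{AC24,LLWZ26}. In that regime slopes are small, and the limit only depends on the Taylor expansion of the growth rule at zero slope.

Several of our tools are borrowed. Effective nonlinearities at a sequence of scales were brought to singular SPDEs by Kupiainen \cite{Kup16}, see also \cite{KM17} and the flow equation of Duch \cite{Duc21}. Gaining a central limit factor by localising one scale at a time is familiar from stochastic homogenisation \cite{AKM17,GO15}. The choice of a relevant parameter by nested intervals goes back to Bleher and Sinai \cite{BS73}, and our last step is a form of Evans' perturbed test function method \cite{Eva89}.

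The comparison principle ties our proof to second-order smoothing, whereas \cite{KWX24} allows higher-order operators. It also gives convergence in the uniform norm rather than in a H\"older norm. We do not treat the whole line, or nonlinearities which are merely Lipschitz. Sections~\ref{sec:forces} and~\ref{sec:reduction} make no use of monotonicity, and may be useful for other equations.

\section{Mixing environments, scales, and averaging}\label{sec:env}

Let $N$ be large, $\delta\coloneqq N^{-1/2}$, $\Lambda\coloneqq\bR\times(\bR/N\mathbb Z)$ and $\bT\coloneqq\bR/\mathbb Z$. We write $z=(t,x)$ and regard functions on $\Lambda$ as periodic functions on $\bR^2$. Let $\cL\coloneqq\partial_t-\partial_x^2$, with heat kernel $P$. An \emph{environment} is a pair of random functions $\zeta\colon\Lambda\to\bR$ and $H\colon\Lambda\times\bR\to\bR$, whose law may depend on $N$. Primes on $H$ denote derivatives in the last variable. We study
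\begin{equation}\label{eq:model}
\cL h=\delta H(z,\partial_xh)+\zeta .
\end{equation}
The following are assumed throughout, with constants independent of $N$.

\begin{conditions}\label{cond}
There exist $\beta\in(0,1]$ and $q\geq0$ such that:
\begin{enumerate}
\item The field $z\mapsto(\zeta(z),H(z,\cdot))$ is stationary, $\E\zeta=0$, and $\zeta,H,H',H''$ are a.s.\ continuous.
\item All moments of the following random variable are bounded:
\[
\sup_{|t|,|x|\leq1}\Big(|\zeta(z)|+\sup_{R\geq1}R^{-q}\|H(z,\cdot)\|_{C^{2+\beta}[-R,R]}\Big).
\]
\item For every $k$ there is $C_k$ such that, whenever the events $E$ and $E'$ are determined by the environment in bounded sets $A$ and $A'\subset\Lambda$,
\[
|\bP[E\cap E']-\bP[E]\bP[E']|\leq C_k\big(1+\operatorname{diam}(A\cup A')\big)^q\operatorname{dist}(A,A')^{-k}.
\]
\item With $\Psi\coloneqq\partial_xP*\zeta$, the numbers
\[
a_N\coloneqq\tfrac12\E H''(0,\Psi(0)),\qquad\sigma_N\coloneqq\Big(\int_\Lambda\E[\zeta(0)\zeta(z)]\,\dif z\Big)^{1/2}
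\]
converge to limits $a$ and $\sigma$.
\end{enumerate}
\end{conditions}

Here $\Psi$ is defined using the periodisation of $\partial_xP$, which is integrable on $\Lambda$. The third condition holds in particular when the range of dependence is finite. The fourth only fixes the parameters of the limit, see Remark~\ref{rem:plane}.

By a \emph{solution} we mean a continuous function $h$, with $\partial_xh$ continuous for $t>0$, which satisfies the equation in the sense of distributions.

\begin{lemma}[Comparison]\label{lem:comp}
Let $\cL h=\mathcal H(z,\partial_xh)$ and $\cL\tilde h=\mathcal H(z,\partial_x\tilde h)+e$, where $\mathcal H$, $\mathcal H'$ and $e$ are continuous. Then
\[
\|h(t)-\tilde h(t)\|_\infty\leq\|h(0)-\tilde h(0)\|_\infty+\int_0^t\|e(s)\|_\infty\,\dif s.
\]
\end{lemma}
\begin{proof}
The difference $w=\tilde h-h$ solves $\cL w=b\,\partial_xw+e$, with $b$ bounded on $[t_0,t]$ for each $t_0>0$. Apply the maximum principle and let $t_0\to0$.
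\end{proof}

For $|c|\leq1$ we put $f^c(t,x)\coloneqq f(t,x-ct)$. The environment $(\zeta^c,H^c)$ satisfies the first three conditions uniformly in $c$, and has the same $\sigma_N$. If $h$ solves \eqref{eq:model}, then
\begin{equation}\label{eq:frame}
\cL h^c=\delta H^c(z,\partial_xh^c)-c\,\partial_xh^c+\zeta^c .
\end{equation}

Adapting the notation of \cite{EKY13}, we write $X\prec b$ if $\|X\|_{L^p}\leq C_{p,\kappa}N^\kappa b$ for all $p<\infty$ and $\kappa>0$, uniformly in any parameters. This relation is stable under sums, products and maxima over polynomially many variables. It implies $|X|\leq N^\kappa b$ outside an event of superpolynomially small probability. We use $\lesssim$ for bounds with a constant independent of $N$, and adopt two conventions.
\begin{itemize}
\item Suprema of random functions are taken over the slab $|t|\leq N^3$. By stationarity, the resulting estimates hold on any slab of polynomial length. Our nonlinear maps only look back a time $o(N^2)$, so an argument which is under control on a longer slab may be smoothly cut off in time. We do this tacitly.
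\item Every variable that we estimate arises from a bounded number of convolutions and of compositions with functions of polynomial growth. It is therefore $\prec N^C$ for some $C$, and events of superpolynomially small probability may be discarded.
\end{itemize}

For $1\leq r\leq N$ let $Q_r\coloneqq[-r^2,r^2]\times[-r,r]$. We measure smooth and rough functions at scale $r$ by
\[
\|\varphi\|_r\coloneqq\max_{i+j\leq2}r^{2i+j}\|\partial_t^i\partial_x^j\varphi\|_\infty,\qquad|f|_r\coloneqq\sup_\eta r^{-3}\Big|\int_{\bR^2}f\eta\Big|,
\]
where $\eta$ ranges over $C^2$ functions supported in a translate of $Q_r$ with $\|\eta\|_r\leq1$. If $s\leq r$ and $\eta$ is supported in a translate of $Q_{Cr}$, a partition of unity gives
\begin{equation}\label{eq:partition}
\Big|\int f\eta\Big|\lesssim r^3|f|_s\|\eta\|_s .
\end{equation}
Hence, for $s\leq r$,
\begin{equation}\label{eq:norms}
\|\varphi\|_s\leq\|\varphi\|_r,\qquad|f|_r\lesssim|f|_s\lesssim\|f\|_\infty,\qquad|f\varphi|_r\lesssim|f|_r\|\varphi\|_r .
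\end{equation}
For a multilinear map $B$ we write $|B|_r$ and $\|B\|_r$ for the suprema of $|B(\varphi_1,\ldots,\varphi_k)|_r$ and $\|B(\varphi_1,\ldots,\varphi_k)\|_r$ over $\|\varphi_i\|_r\leq1$. By \eqref{eq:norms}, $|B|_r\lesssim|B|_s$ for $s\leq r$.

Fix a smooth $\chi$, supported in $Q_1$ and equal to $1$ on $Q_{1/2}$, and define
\[
K_r(t,x)\coloneqq P(t,x)\chi(t/r^2,x/r),\qquad G_r\coloneqq\partial_xK_r,\qquad\cL(K_r*f)\eqqcolon f-J_r*f .
\]
These kernels vanish for $t<0$, and $\int G_r=0$, $\|G_r\|_{L^1}\lesssim r$, $\|K_r\|_{L^1}\lesssim r^2$. For $s\leq s'\leq2s$, both $s^3J_s$ and $s(K_{s'}-K_s)$ are smooth bump functions at scale $s$. Thus for $r\leq R$ and each fixed $k\geq0$,
\begin{equation}\label{eq:kernels}
\|\partial_x^k(K_R-K_r)*f\|_r\lesssim\sum_{s=r,2r,4r,\ldots\leq R}s^{2-k}|f|_s,\qquad\|\partial_x^kJ_r*f\|_r\lesssim r^{-k}|f|_r .
\end{equation}

A random field $f$ has \emph{range} $\ell$ if it is a translation-covariant function of the environment, and $f(z)$ only depends on the environment in $z+Q_{C\ell}$, with $C$ independent of $N$. For a random map $\varphi\mapsto B[\varphi]$ we require in addition that $B[\varphi](z)$ only depend on $\varphi$ in that box. The next lemma applies to each environment $(\zeta^c,H^c)$.

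\begin{lemma}[Averaging]\label{lem:avg}
Let $1\leq\ell\leq r\leq N$. Let $f$ be a continuous field and $B$ a linear map, both of range $\ell$.
\begin{enumerate}
\item If $f(0)\prec b$, and $|\eta|\leq1$ is deterministic and supported in a subset of the slab of volume $\mathsf v$, then $\int(f-\E f)\eta\prec(\ell^3\mathsf v)^{1/2}b$.
\item If $|f|_\ell\prec b$, then $|f-\E f|_r\prec(\ell/r)^{3/2}b$.
\item If $|B|_\ell\prec b$, then $|B-\E[B1]\,\mathrm{id}|_r\prec(\ell/r)b$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first two parts we may assume $\E f=0$. The first is trivial if $\mathsf v\leq\ell^3$. Otherwise write the $2p$-th moment as an integral of $\E[f(z_1)\cdots f(z_{2p})]$. Suppose some $z_i$ is at parabolic distance at least $N^\kappa\ell$ from all the others. Davydov's inequality $|\mathrm{Cov}(X,Y)|\leq8\alpha^{1/2}\|X\|_{L^4}\|Y\|_{L^4}$, where $\alpha$ is the mixing coefficient, shows that the integrand is then $O(N^{-k}b^{2p})$ for every $k$. In the remaining configurations the points form at most $p$ clusters, and these configurations have volume
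\[
\lesssim\sum_{j\leq p}\mathsf v^j(N^\kappa\ell)^{3(2p-j)}\lesssim N^{6p\kappa}(\ell^3\mathsf v)^p .
\]
H\"older's inequality concludes the first part.

For the second, let $\varrho$ be a smooth even probability density at scale $\ell$, and let $\eta$ be a test function at scale $r$. Taylor's formula gives $\|\eta-\varrho*\eta\|_\ell\lesssim(\ell/r)^2$. By \eqref{eq:partition} we may replace $f$ with $\tilde f\coloneqq\varrho*f$, at a cost of $(\ell/r)^2|f|_\ell$. The field $\tilde f$ has range $\ell$, and $\tilde f(0)\prec b$. By stationarity and a union bound, it suffices to consider $\eta$ supported in $Q_{2r}$. Let $I(y)$ be the integral of $\tilde f$ over the rectangle between the lower left corner of $Q_{2r}$ and $y$. Then
\[
\Big|\int\tilde f\eta\Big|=\Big|\int I\,\partial_t\partial_x\eta\Big|\leq r^{-3}\int_{Q_{2r}}|I| .
\]
The right hand side does not depend on $\eta$, and is $\prec(\ell r)^{3/2}b$ by the first part.

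For the third part, fix $z$ and write $B\varphi-\varphi B1=B(\varphi-\varphi(z))-(\varphi-\varphi(z))B1$. On $z+Q_\ell$ this is unchanged if $\varphi-\varphi(z)$ is multiplied by a cut-off at scale $C\ell$, and the product has $\|\cdot\|_\ell\lesssim(\ell/r)\|\varphi\|_r$. Hence $|B\varphi-\varphi B1|_\ell\lesssim(\ell/r)|B|_\ell\|\varphi\|_r$. Now apply the second part to $B1$, and use \eqref{eq:norms}.
\end{proof}

In particular $|\zeta^c|_r\prec r^{-3/2}$. Together with \eqref{eq:kernels} this gives, for $1\leq r\leq R\leq N$ and $k\in\{0,1\}$,
\begin{equation}\label{eq:noise}
\|K_r*\zeta^c\|_\infty\prec r^{1/2},\qquad\|G_r*\zeta^c\|_\infty\prec1,\qquad\|\partial_x^k(G_R-G_r)*\zeta^c\|_r\prec r^{-1/2-k}.
\end{equation}
The periodisation of $\partial_xP-G_N$ is $O(N^{-2}e^{-t/N^2})$. Applying the first part of the lemma on successive time intervals of length $N^2$, we obtain
\begin{equation}\label{eq:Psi}
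\Psi(0)-G_r*\zeta(0)\prec r^{-1/2},\qquad\Psi(0)\prec1 .
\end{equation}

\begin{remark}[Environments on the plane]\label{rem:plane}
Suppose that on $|x|\leq N/4$ the environment agrees in law with a fixed environment on $\bR^2$, and that both satisfy the first three conditions. Then the fourth is automatic, with $a$ and $\sigma$ given by the same formulae on $\bR^2$. Indeed the covariance of $\zeta$ decays rapidly, and in both settings $\Psi$ can be replaced by $G_{\sqrt N}*\zeta$ with an error tending to zero in every $L^p$, as in \eqref{eq:Psi}.
\end{remark}

\section{Effective forces}\label{sec:forces}

Fix an integer $n\geq\max(190/\beta,n_0)$, where $n_0$ is the absolute constant of Lemma~\ref{lem:coupling}, and set
\[
L\coloneqq N^{1/n},\qquad r_0\coloneqq L^2,\qquad r_1\coloneqq NL^{-38},\qquad r_2\coloneqq NL^{-10}.
\]
From now on a \emph{scale} is a power of $L$ between $r_0$ and $r_2$. There are boundedly many scales, so the factors hidden in $\prec$ do not accumulate in an induction over them. Any positive power of $L$ absorbs these factors. We put
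\begin{equation}\label{eq:g}
g_r\coloneqq\delta r^{1/2}\leq L^{-5},\qquad\theta_r\coloneqq L\delta r^{-1/2},\qquad\cB_r\coloneqq\{\varphi\in C^2(\Lambda):\|\varphi\|_r\leq Lr^{-1/2}\},
\end{equation}
and note that $Lr\,\theta_r=L^2g_r\leq L^{-3}$.

A \emph{force} is a random map $\varphi\mapsto V[\varphi]$ on continuous functions which is causal, i.e.\ $V[\varphi](t,\cdot)$ only depends on $\varphi$ up to time $t$. Its directional derivatives are denoted $\D^kV[\varphi]$. We treat two models in parallel, each consisting of a bare force, a noise and an initial scale $s_0$:
\begin{equation}\label{eq:models}
\begin{aligned}
\cV[u]&\coloneqq\delta H^c(\cdot,u)-cu,&\qquad\xi&\coloneqq\zeta^c,&\qquad s_0&=r_0,\\
\hat\cV[u]&\coloneqq\delta a_Nu^2-\hat cu,&\hat\xi&\coloneqq\rho_{r_1}*\zeta^c,&s_0&=r_1 .
\end{aligned}
\end{equation}
Here $\rho_s\coloneqq s^{-1}\rho(\cdot/s)$ for a smooth even probability density $\rho$ on $[-1,1]$, and convolution with it is in space only. The constants $c\prec\delta$ and $|\hat c|\leq3\theta_{r_1}$ will be chosen below. Hats always refer to the second, quadratic model. Everything up to Lemma~\ref{lem:step} applies to both models, and we write it without hats.

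By \eqref{eq:noise} we have $G_{r_1}*\hat\xi=\rho_{r_1}'*K_{r_1}*\zeta^c\prec r_1^{-1/2}$ uniformly on the slab. Since $Lr_0^{-1/2}=1$, both models therefore satisfy $\|G_{s_0}*\xi\|_\infty\prec Ls_0^{-1/2}$, as well as
\begin{equation}\label{eq:bare}
\|\D^k\cV[u]\|_\infty\prec\delta(Ls_0^{-1/2})^{2-k}\quad\text{for }k=0,1,2,\qquad\text{whenever }\|u\|_\infty\prec Ls_0^{-1/2}.
\end{equation}

The effective force at scale $r$ should solve $V_r[\varphi]=\cV[\varphi+G_r*(\xi+V_r[\varphi])]$, in which $\varphi$ stands for the part of the slope living on larger scales. We solve this only approximately, by finitely many iterations, so that the result is strictly local and defined for every environment.

\begin{definition}\label{def:flow}
Given a force $V$ and a kernel $\Gamma$, let $\psi\coloneqq\Gamma*\xi$ and
\begin{equation}\label{eq:picard}
\Phi_0\coloneqq\varphi+\psi,\qquad\Phi_{j+1}\coloneqq\varphi+\psi+\Gamma*V[\Phi_j],\qquad\Phi\coloneqq\Phi_n\eqqcolon\varphi+\psi+w .
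\end{equation}
Put $(\mathcal R_\Gamma V)[\varphi]\coloneqq V[\Phi]$. The \emph{effective forces} are $V_{s_0}\coloneqq\mathcal R_{G_{s_0}}\cV$ and $V_{Lr}\coloneqq\mathcal R_{G_{Lr}-G_r}V_r$.
\end{definition}

By induction, $V_r$ is a force of range $r$. For a force of finite range we write
\[
m_0(V)\coloneqq\E\,V[0](0),\qquad m_1(V)\coloneqq\E\,(\D V[0]1)(0),
\]
\[
[V]_{0,r}\coloneqq\sup_{\varphi\in\cB_r}|V[\varphi]-m_0(V)|_r,\qquad[V]_{k,r}\coloneqq\sup_{\varphi\in\cB_r}|\D^kV[\varphi]|_r\quad(k\geq1).
\]

\begin{definition}
A force $V$ is \emph{$\eps$-controlled} at scale $r$ if
\[
[V]_{0,r}\prec\eps L^3\delta r^{-1},\qquad[V]_{1,r}\prec\eps\theta_r,\qquad[V]_{2,r}\prec\eps\delta .
\]
\end{definition}

In the step from $r$ to $R=Lr$ we write $\sR_k\coloneqq\D^kV_R[\varphi]-\D^kV_r[\Phi]$. Then $\sR_0=0$, and by the chain rule
\begin{equation}\label{eq:chain}
\sR_1=\D V_r[\Phi]\D w,\qquad\sR_2=\D^2V_r[\Phi](\mathrm{id}+\D w,\mathrm{id}+\D w)-\D^2V_r[\Phi]+\D V_r[\Phi]\D^2w .
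\end{equation}

\begin{lemma}[One step]\label{lem:step}
Let $V_r$ be $1$-controlled at a scale $r<r_2$, and let $R=Lr$. Then, uniformly over $\varphi\in\cB_R$,
\begin{equation}\label{eq:w}
\|w\|_r\prec L^4\delta,\qquad\|\D w\|_r\prec L^2g_r,\qquad\|\D^2w\|_r\prec R\delta,\qquad\|\Phi_{n+1}-\Phi_n\|_r\prec N^{-3},
\end{equation}
\begin{equation}\label{eq:R}
|\sR_1|_r\prec L^2g_r\theta_r,\qquad|\sR_2|_r\prec L^2g_r\delta .
\end{equation}
Moreover $\Phi_0,\ldots,\Phi_{n+1}\in\cB_r$ outside a negligible event, and $\Delta\coloneqq V_R-V_r$ satisfies
\begin{equation}\label{eq:incr}
|\Delta[0]|_r\prec L\delta r^{-1},\qquad|\D\Delta[0]|_r\prec\delta r^{-1/2}.
\end{equation}
The bounds \eqref{eq:w} and \eqref{eq:R} also hold for the step from $\cV$ to $V_{s_0}$, with $r=R=s_0$ and supremum norms throughout. The force $V_{s_0}$ is $1$-controlled at scale $s_0$.
\end{lemma}
\begin{proof}
The kernel $\Gamma=G_R-G_r$ annihilates constants, and $\|\Gamma*f\|_r\lesssim R|f|_r$ by \eqref{eq:kernels}. Also $\|\varphi\|_r\leq L^{1/2}r^{-1/2}$, and $\|\psi\|_r\prec r^{-1/2}$ by \eqref{eq:noise}. Put $w_j\coloneqq\Phi_j-\varphi-\psi$. If $\Phi_j\in\cB_r$, then
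\[
\|w_{j+1}\|_r\lesssim R[V_r]_{0,r}\prec L^4\delta\leq r^{-1/2},
\]
so $\Phi_{j+1}\in\frac12\cB_r$ outside a negligible event. Differentiating \eqref{eq:picard} gives
\begin{align*}
\|\D w_{j+1}\|_r&\lesssim R[V_r]_{1,r}(1+\|\D w_j\|_r),\\
\|\D^2w_{j+1}\|_r&\lesssim R[V_r]_{2,r}(1+\|\D w_j\|_r)^2+R[V_r]_{1,r}\|\D^2w_j\|_r ,
\end{align*}
and convexity of $\cB_r$ gives $\|w_{j+1}-w_j\|_r\lesssim R[V_r]_{1,r}\|w_j-w_{j-1}\|_r$. Since $R[V_r]_{1,r}\prec L^2g_r\leq L^{-3}$ and $L^{-3n}=N^{-3}$, induction on $j$ proves \eqref{eq:w}. Then \eqref{eq:R} follows from \eqref{eq:chain}.

For $\varphi=0$ we have $\|\Phi\|_r\prec r^{-1/2}$, and for $k=0,1$
\[
|\D^k\Delta[0]|_r\leq[V_r]_{k+1,r}\|\Phi\|_r+|\sR_k|_r .
\]
This gives \eqref{eq:incr}, because $L^2g_r\theta_r\leq\delta r^{-1/2}$.

For the first step we repeat the argument in supremum norms, using $\|G_{s_0}\|_{L^1}\lesssim s_0$. All iterates are $\prec Ls_0^{-1/2}$, and the three bounds \eqref{eq:bare} are at least as strong as those which define $1$-control. The last assertion then follows from \eqref{eq:bare}, \eqref{eq:R} and \eqref{eq:norms}.
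\end{proof}

The bounds \eqref{eq:incr} are too weak to be summed directly, since they are largest at the smallest scale. Mixing supplies the missing decay.

\begin{lemma}[Summing the steps]\label{lem:sum}
For scales $s_0\leq s\leq R$, let $W_s$ be a force of range $s$ and let $\eps_s>0$. Assume that $\eps_{s_0}=1$, that $\eps_ss^{1/2}$ is non-decreasing, and that $W_{s_0}$ is $1$-controlled at scale $s_0$. Assume that for $s<R$ the forces $\Delta_s\coloneqq W_{Ls}-W_s$ satisfy
\begin{equation}\label{eq:increps}
|\Delta_s[0]|_s\prec\eps_sL\delta s^{-1},\qquad|\D\Delta_s[0]|_s\prec\eps_s\delta s^{-1/2}.
\end{equation}
If $[W_R]_{2,R}\prec\eps_R\delta$ and $|m_1(W_R)|\leq\eps_R\theta_R$, then $W_R$ is $\eps_R$-controlled at scale $R$.
\end{lemma}
\begin{proof}
Write $W_R=W_{s_0}+\sum_{s<R}\Delta_s$, and apply Lemma~\ref{lem:avg} to each term, with $\ell=s_0$ or $\ell=Ls$. As $\eps_s(s/R)^{1/2}\leq\eps_R$, we obtain
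\begin{align*}
|W_R[0]-m_0(W_R)|_R&\prec\Big(\frac{s_0}R\Big)^{3/2}\frac{L^3\delta}{s_0}+\sum_{s<R}\Big(\frac{Ls}R\Big)^{3/2}\frac{\eps_sL\delta}s\lesssim\frac{\eps_RL^3\delta}R,\\
|\D W_R[0]-m_1(W_R)\,\mathrm{id}|_R&\prec\frac{s_0}R\,\theta_{s_0}+\sum_{s<R}\frac{Ls}R\,\eps_s\delta s^{-1/2}\lesssim\eps_R\theta_R .
\end{align*}
The ball $\cB_R$ has radius $LR^{-1/2}$. The mean value theorem therefore gives first $[W_R]_{1,R}\prec\eps_R\theta_R$, and then $[W_R]_{0,R}\prec\eps_RL^3\delta/R$.
\end{proof}

The one quantity which does not improve by averaging is the mean drift $m_1$. We control it by choosing the frame.

\begin{proposition}[Choice of frame]\label{prop:frame}
For large $N$ there is $c\prec\delta$ such that, in the first model of \eqref{eq:models}, $V_r$ is $1$-controlled at scale $r$ and $|m_1(V_r)|\leq\theta_r$ for every scale $r$.
\end{proposition}
\begin{proof}
Each $m_1(V_r)$ is continuous in $c$, by continuity of the environment and dominated convergence. We construct nested compact intervals $I_r$ such that $c\mapsto m_1(V_r)$ maps $I_r$ onto $[-\theta_r,\theta_r]$, and $V_r$ is $1$-controlled at scale $r$ uniformly in $c\in I_r$. Recall that if the image of a compact interval under a continuous function contains $[-\theta,\theta]$, then some compact subinterval has exactly this image.

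Let $A(c)\coloneqq\E H'(0,G_{r_0}*\zeta^c(0))$ and $c_0\coloneqq\delta(2+\sup_{|c|\leq1}|A(c)|)$, so that $c_0\prec\delta$. For $|c|\leq c_0$, Lemma~\ref{lem:step} gives
\[
m_1(V_{r_0})=\delta A(c)-c+o(\delta).
\]
The image of $[-c_0,c_0]$ thus contains $[-\delta,\delta]=[-\theta_{r_0},\theta_{r_0}]$, which defines $I_{r_0}$.

Given $I_r$, let $R=Lr$. By \eqref{eq:incr}, $|m_1(V_R)-m_1(V_r)|\prec\theta_r/L$ on $I_r$. Hence the image of $I_r$ under $m_1(V_R)$ contains $[-\theta_r/2,\theta_r/2]\supset[-\theta_R,\theta_R]$, which defines $I_R$. On this interval $[V_R]_{2,R}\prec\delta$ by \eqref{eq:R}, and Lemma~\ref{lem:sum} with $\eps_s\equiv1$ shows that $V_R$ is $1$-controlled. Any $c\in I_{r_2}$ has the required properties.
\end{proof}

\section{Reduction to a quadratic nonlinearity}\label{sec:reduction}

We fix $c$ as in Proposition~\ref{prop:frame}, and write $\Pi(\varphi_1,\varphi_2)\coloneqq\varphi_1\varphi_2$. The next lemma identifies the coupling constant. It is the only place where the H\"older continuity of $H''$ is needed.

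\begin{lemma}\label{lem:second}
Uniformly over $\varphi\in\cB_{r_1}$,
\[
|\D^2V_{r_1}[\varphi]-2\delta a_N\Pi|_{r_1}\prec L^2g_{r_1}\delta,\qquad|\D^2\hat V_{r_1}[\varphi]-2\delta a_N\Pi|_{r_1}\prec L^2g_{r_1}\delta .
\]
\end{lemma}
\begin{proof}
The second bound is \eqref{eq:R} for the first step of the quadratic model. For the other, unwinding Definition~\ref{def:flow} gives $V_{r_1}[\varphi]=\cV[u]$, where $u$ is the sum of $\varphi$, of $G_{r_1}*\zeta^c$, and of one term $w$ for each step. Applying \eqref{eq:R} at each step,
\[
|\D^2V_{r_1}[\varphi]-\delta(H^c)''(\cdot,u)\Pi|_{r_1}\prec L^2g_{r_1}\delta .
\]
Let $\ell\coloneqq N^{1/5}$ and $f\coloneqq(H^c)''(\cdot,G_\ell*\zeta^c)$. We have $r_1\geq N^{4/5}$, so by \eqref{eq:noise} and \eqref{eq:w}
\[
\|u-G_\ell*\zeta^c\|_\infty\prec Lr_1^{-1/2}+\ell^{-1/2}+L^4\delta\lesssim N^{-1/10}.
\]
Hence $\|(H^c)''(\cdot,u)-f\|_\infty\prec N^{-\beta/10}$. The field $f$ has range $\ell$, so $|f-\E f|_{r_1}\prec(\ell/r_1)^{3/2}\leq N^{-9/10}$ by Lemma~\ref{lem:avg}.

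It remains to compute $\E f$. We have $G_\ell*\zeta^c(0)=\int G_\ell(t,x+ct)\zeta(-t,-x)\,\dif t\,\dif x$, and
\[
\int|G_\ell(t,x+ct)-G_\ell(t,x)|\,\dif t\,\dif x\leq|c|\int t\,|\partial_xG_\ell|\lesssim|c|\ell^2\prec N^{-1/10}.
\]
With \eqref{eq:Psi} this yields $G_\ell*\zeta^c(0)-\Psi(0)\prec N^{-1/10}$, and so $\E f-2a_N\prec N^{-\beta/10}$. We conclude by \eqref{eq:norms}, since $N^{-\beta/10}\leq L^{-19}=g_{r_1}$.
\end{proof}

At scale $r_1$ the two models therefore have almost the same quadratic part. Their constant and linear parts are unrelated, but we now show that this discrepancy dies out at larger scales.

\begin{proposition}[The two models merge]\label{prop:merge}
Let $\eps_r\coloneqq(r_1/r)^{1/2}$. For large $N$ there is $|\hat c|\leq3\theta_{r_1}$ such that $U_r\coloneqq V_r-\hat V_r$ is $\eps_r$-controlled at every scale $r\geq r_1$.
\end{proposition}
\begin{proof}
Note that $\eps_rg_r=g_{r_1}$. We construct nested compact intervals $\hat I_r$, mapped onto $[-\eps_r\theta_r,\eps_r\theta_r]$ by the continuous function $\hat c\mapsto m_1(U_r)$, on which
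\begin{equation}\label{eq:ind}
U_r\text{ is }\eps_r\text{-controlled at scale }r,\qquad[U_r]_{2,r}\prec L^2g_{r_1}\delta,\qquad[\hat V_r]_{3,r}\prec r\delta^2 .
\end{equation}

We start with the third derivative. In one step of the quadratic model, let $T_j$ be the third derivative of $\varphi\mapsto\hat V_r[\hat\Phi_j]$. It is the sum of $\D^3\hat V_r(\D\hat\Phi_j,\D\hat\Phi_j,\D\hat\Phi_j)$, three terms $\D^2\hat V_r(\D^2\hat w_j,\D\hat\Phi_j)$, and $\D\hat V_r(\Gamma*T_{j-1})$, with $T_{-1}=0$. If $\hat V_r$ is $1$-controlled and $[\hat V_r]_{3,r}\prec r\delta^2$, the proof of Lemma~\ref{lem:step} gives inductively
\begin{equation}\label{eq:third}
|T_j|_r\prec r\delta^2+R\delta^2+L^2g_r\,R\delta^2\lesssim R\delta^2 .
\end{equation}
The same computation applies to the first step, where $\D^3\hat\cV=0$.

At $r=r_1$, \eqref{eq:ind} thus holds for all $|\hat c|\leq3\theta_{r_1}$, by Lemmas~\ref{lem:step} and~\ref{lem:second}. For $\varphi=0$ the first step has $\|\hat\Phi\|_\infty\prec r_1^{-1/2}$, so $m_1(\hat V_{r_1})=-\hat c+o(\theta_{r_1})$ by \eqref{eq:R}. Since $|m_1(V_{r_1})|\leq\theta_{r_1}$, the interval $\hat I_{r_1}$ exists.

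Now assume \eqref{eq:ind} on $\hat I_r$, and write $\eps=\eps_r$, $R=Lr$. Then $\hat V_r=V_r-U_r$ is $1$-controlled, so Lemma~\ref{lem:step} applies to both models. Let $\varphi\in\cB_R$. Since $\hat\psi=\rho_{r_1}*\psi$, \eqref{eq:noise} gives
\[
\|\psi-\hat\psi\|_r\leq r_1\|\partial_x\psi\|_r\prec\eps r^{-1/2}.
\]
We claim that for $j\leq n$
\begin{equation}\label{eq:diffw}
\|\Phi_j-\hat\Phi_j\|_r\prec\eps r^{-1/2},\qquad\|\D w_j-\D\hat w_j\|_r\prec\eps L^2g_r,\qquad\|\D^2w_j-\D^2\hat w_j\|_r\prec\eps R\delta .
\end{equation}
This holds for $j=0$. If it holds for $j$, write
\[
E_k\coloneqq\D^kV_r[\Phi_j]-\D^k\hat V_r[\hat\Phi_j]=\D^kU_r[\Phi_j]+\big(\D^k\hat V_r[\Phi_j]-\D^k\hat V_r[\hat\Phi_j]\big).
\]
The bracket is bounded by $[\hat V_r]_{k+1,r}\|\Phi_j-\hat\Phi_j\|_r$, and therefore
\begin{equation}\label{eq:E}
|E_0-m_0(U_r)|_r\prec\eps L^3\delta r^{-1},\qquad|E_1|_r\prec\eps\theta_r,\qquad|E_2|_r\prec\eps\delta .
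\end{equation}
Subtract the two recursions \eqref{eq:picard}, and their derivatives. The three quantities in \eqref{eq:diffw} at step $j+1$ are then respectively $\prec$
\[
\eps r^{-1/2}+\eps L^4\delta,\qquad R\theta_r\,\eps(1+L^2g_r),\qquad R\delta\,\eps(1+L^2g_r+R\theta_r).
\]
By \eqref{eq:g} this proves the claim.

The terms \eqref{eq:chain} are sums of products of $\D V_r[\Phi]$, $\D^2V_r[\Phi]$, $\D w$ and $\D^2w$. By \eqref{eq:diffw} and \eqref{eq:E}, the differences $\sR_k-\hat\sR_k$ thus satisfy \eqref{eq:R} with an extra factor $\eps$. We insert this in
\[
\D^kU_R[\varphi]=\D^kU_r[\Phi]+\big(\D^k\hat V_r[\Phi]-\D^k\hat V_r[\hat\Phi]\big)+(\sR_k-\hat\sR_k).
\]
For $k=2$ we obtain
\[
[U_R]_{2,R}\prec L^2g_{r_1}\delta+\eps g_r\delta+\eps L^2g_r\delta\lesssim L^2g_{r_1}\delta\leq\eps_R\delta .
\]
For $k=0,1$ and $\varphi=0$, where $\|\Phi\|_r\prec r^{-1/2}$, we obtain
\[
|(U_R-U_r)[0]|_r\prec\eps\theta_rr^{-1/2}=\eps L\delta r^{-1},\qquad|\D(U_R-U_r)[0]|_r\prec\eps\delta r^{-1/2},
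\]
which is \eqref{eq:increps}. In particular $|m_1(U_R)-m_1(U_r)|\prec\eps\theta_r/L$, so $\hat I_R\subset\hat I_r$ can be chosen as in Proposition~\ref{prop:frame}. On $\hat I_R$, Lemma~\ref{lem:sum} with $s_0=r_1$ shows that $U_R$ is $\eps_R$-controlled. Together with \eqref{eq:third}, this gives \eqref{eq:ind} at scale $R$. Finally we take $\hat c\in\hat I_{r_2}$.
\end{proof}

We fix this $\hat c$ and put $m\coloneqq m_0(V_{r_2})$. The \emph{corrector} and the \emph{smoothed force} are
\[
\Xi[\varphi]\coloneqq K_{r_2}*(\xi+V_{r_2}[\varphi]-m),\qquad\cE[\varphi]\coloneqq J_{r_2}*(\xi+V_{r_2}[\varphi]-m).
\]
We define $\hat m$, $\hat\Xi$ and $\hat\cE$ in the same way. All these maps are causal.

\begin{corollary}[Approximate solutions]\label{cor:approx}
Let $r=r_2$. The following hold uniformly over $\varphi\in\cB_r$.
\begin{enumerate}
\item In both models, $\|\Xi[\varphi]\|_\infty\prec r^{1/2}$, and $\|\partial_x^k\cE[\varphi]\|_r\prec r^{-3/2-k}$ for $k\leq5$.
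\item In both models, $e[\varphi]\coloneqq V_r[\varphi]-\cV[\varphi+\partial_x\Xi[\varphi]]$ satisfies $\|e[\varphi]\|_\infty\prec N^{-3}$. Wherever $\varphi=\partial_x\bar h$, the function $\tilde h\coloneqq\bar h+\Xi[\varphi]$ solves
\begin{equation}\label{eq:approx}
\cL\tilde h=\cV[\partial_x\tilde h]+\xi-m+\big(\cL\bar h-\cE[\varphi]\big)+e[\varphi].
\end{equation}
\item $\|\cE[\varphi]-\hat\cE[\varphi]\|_\infty\prec\delta^3/L$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $f\coloneqq V_r[\varphi]-m$. For each scale $s\geq s_0$ we have $V_r[\varphi]=V_s[\varphi_s]$ with some $\varphi_s\in\cB_s$, and $|m-m_0(V_s)|\prec L\delta/s$ by \eqref{eq:incr}. Thus $|f|_s\prec L^3\delta/s$, and $\|f\|_\infty\prec L^2\delta/s_0$ by \eqref{eq:bare}. Decomposing $K_r$ along the scales,
\[
\|K_r*f\|_\infty\prec L^2\delta s_0+\sum_{s<r}L^5\delta s\lesssim L^4g_r\,r^{1/2}\leq r^{1/2}.
\]
Also $|f|_r\prec L^3g_r\,r^{-3/2}$ and $|\xi|_r\prec r^{-3/2}$. The first part now follows from \eqref{eq:kernels} and \eqref{eq:noise}.

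For the second, write $V_s[\varphi]=\cV[u_s[\varphi]]$, where $u_{s_0}[\varphi]=\Phi$ and $u_{Ls}[\varphi]=u_s[\Phi]$ in the respective steps. The last bound of \eqref{eq:w} says that $\Phi$ differs from $\varphi+\Gamma*(\xi+V[\Phi])$ by a term $\prec N^{-3}$. By induction on $s$,
\[
\big\|u_s[\varphi]-\varphi-G_s*(\xi+V_s[\varphi])\big\|_\infty\prec N^{-3}\qquad\text{uniformly over }\varphi\in\cB_s .
\]
Taking $s=r$ and using \eqref{eq:bare} bounds $e[\varphi]$. The identity \eqref{eq:approx} follows from $\cL\Xi=\xi+V_r-m-\cE$.

For the third part we use $\eps_r=L^{-14}$ and $r^{-1}=L^{10}\delta^2$. They give
\begin{align*}
\|J_r*(U_r[\varphi]-m_0(U_r))\|_\infty&\prec\eps_rL^3\delta r^{-1}=\delta^3/L,\\
\|J_r*(\xi-\hat\xi)\|_\infty\leq r_1\|\partial_xJ_r*\xi\|_\infty&\prec r_1r^{-5/2}=\delta^3/L^{13}.\qedhere
\end{align*}
\end{proof}

\section{Convergence to the KPZ equation}\label{sec:main}

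Fix $T>0$ and $\sh_0\in C(\bT)$, and let $W$ be a cylindrical Wiener process on $L^2(\bT)$. The \emph{Hopf--Cole solution} with parameters $(a,\sigma)$ is $\sh\coloneqq a^{-1}\log(1+aY)$, where $Y$ solves the It\^o equation
\begin{equation}\label{eq:SHE}
\dif Y=\partial_x^2Y\,\dif t+\sigma(1+aY)\,\dif W,\qquad Y(0)=a^{-1}(e^{a\sh_0}-1).
\end{equation}
For $a=0$ these formulae are read as limits, so that $\sh=Y$. The field $1+aY$ solves the multiplicative stochastic heat equation, and is a.s.\ continuous and strictly positive \cite{Wal86,Mue91}.

We first treat the quadratic model, whose noise is smooth on the macroscopic length $\mu\coloneqq r_1/N=L^{-38}$.

\begin{proposition}[The quadratic model]\label{prop:quad}
Let $\sh_0$ be smooth and $h_0\coloneqq\delta^{-1}\sh_0(\cdot/N)$. Let $\hat h$ solve $\cL\hat h=\hat\cV[\partial_x\hat h]+\hat\xi-\hat m$ with $\hat h(0)=h_0$. There are constants $\hat C_N$, independent of $T$ and $\sh_0$, such that
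\[
\delta\hat h(N^2t,Nx+\hat cN^2t)-\hat C_Nt\longrightarrow\sh(t,x)
\]
in law in $C([0,T]\times\bT)$. Moreover, with probability tending to $1$,
\begin{equation}\label{eq:osc}
|\hat h(t,x)-\hat h(t,y)|\leq L^{1/4}r_2^{1/2}\qquad\text{for all }0\leq t\leq TN^2,\ |x-y|\leq r_2 .
\end{equation}
\end{proposition}
\begin{proof}
The solution exists globally, since the Hopf--Cole transform makes the equation linear. Let $v\coloneqq c-\hat c$. The function $\mathsf k(t,x)\coloneqq\delta\hat h(N^2t,Nx+\hat cN^2t)+N^{3/2}\hat mt$ solves
\begin{equation}\label{eq:k}
\cL\mathsf k=a_N(\partial_x\mathsf k)^2+\partial_tS,\qquad S(t,x)\coloneqq N^{3/2}\int_0^t(\rho_{r_1}*\zeta^v)(N^2s,Nx)\,\dif s .
\end{equation}

Let $Y_N$ solve \eqref{eq:SHE} with $(a,\sigma,W)$ replaced by $(a_N,\sigma_N,\rho_\mu*W)$. We use the standard moment estimates for mild solutions \cite{Wal86,BC95}, which follow from the Burkholder--Davis--Gundy inequality, Gronwall's lemma and Kolmogorov's criterion. They are uniform in $\mu$, because $\rho_\mu*$ is a contraction on $L^2(\bT)$. They show that $Y_N\to Y$ uniformly in probability, and that $\sup_{t\leq T}\|Y_N(t)\|_{C^{0.49}}$ is tight. The derivative $\partial_xY_N$ solves a linear equation of the same type, with the source $\sigma_N(1+a_NY_N)\,\dif(\rho_\mu'*W)$. As $\|\rho'_\mu\|_{L^1}\lesssim\mu^{-1}$, the same estimates show that $\mu\|\partial_xY_N\|_\infty$ is tight. By strict positivity of $1+aY$, these three statements carry over to $\sh_N\coloneqq a_N^{-1}\log(1+a_NY_N)$, with limit $\sh$. By It\^o's formula,
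\[
\dif\sh_N=\big(\partial_x^2\sh_N+a_N(\partial_x\sh_N)^2-b_N\big)\dif t+\sigma_N\,\dif(\rho_\mu*W),\qquad b_N\coloneqq\tfrac12a_N\sigma_N^2\|\rho_\mu\|_{L^2}^2 .
\]

Couple $W$ to the environment by Lemma~\ref{lem:coupling}. With probability tending to $1$, the function $Z\coloneqq S-\sigma_N\rho_\mu*W$ and its first two space derivatives are then bounded by $\mu^3$, and $\|\partial_x\sh_N\|_\infty\leq\mu^{-2}$. On this event $\sh_N+b_Nt+Z$ solves \eqref{eq:k} up to the error
\[
-\partial_x^2Z-a_N\,\partial_xZ\,(2\partial_x\sh_N+\partial_xZ)=O(\mu).
\]
Lemma~\ref{lem:comp} gives $\|\mathsf k-b_Nt-\sh_N\|_\infty\lesssim\mu$. This proves the convergence, with $\hat C_N=b_N-N^{3/2}\hat m$. It also shows that the spatial oscillation of $\mathsf k$ over distances $r_2/N=L^{-10}$ is at most $L^{-4.9}$ times a tight variable. Since $r_2^{1/2}=\delta^{-1}L^{-5}$, this implies \eqref{eq:osc}.
\end{proof}

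We come to our main result.

\begin{theorem}[Weak universality]\label{thm:main}
Under Conditions~\ref{cond} there are constants $v_N$ and $C_N$, depending only on the law of the environment, such that the following holds. Let $T>0$, and let $h$ be a solution of \eqref{eq:model} on $[0,TN^2]$ for which $N^{-1/2}h(0,N\cdot)$ converges uniformly, in probability, to a deterministic $\sh_0\in C(\bT)$. Then
\[
N^{-1/2}h(N^2t,Nx-v_NN^2t)-C_Nt\longrightarrow\sh(t,x)
\]
in law in $C([0,T]\times\bT)$, where $\sh$ is the Hopf--Cole solution with parameters $(a,\sigma)$ started from $\sh_0$. Moreover $v_N=O(N^{-1/2+\kappa})$ for every $\kappa>0$.
\end{theorem}
\begin{proof}
Write $r=r_2$, assume first that $\sh_0$ is smooth, and let $h_0$ and $\hat h$ be as in Proposition~\ref{prop:quad}. Note that $\|\partial_x^kh_0\|_\infty\lesssim r^{1/2-k}$ for $k\geq1$. We work on the event on which \eqref{eq:osc} holds and all the bounds of Corollary~\ref{cor:approx} hold with a factor $L^{1/8}$. Its probability tends to $1$.

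\emph{The effective equation.} Let $\vartheta(t)=\vartheta_1(t/r^2)$, where $\vartheta_1$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Consider
\begin{equation}\label{eq:eff}
\cL\bar h=f\coloneqq\vartheta\,\hat\cE[\partial_x\bar h]-(1-\vartheta)\,\partial_x^2h_0,\qquad\bar h(t)=h_0\quad\text{for }t\leq0 .
\end{equation}
On bounded time intervals the causal map $\hat\cE$ is locally Lipschitz for the supremum norm, and its values are smooth. The mild form of \eqref{eq:eff} therefore has a unique maximal solution, which is smooth and exists as long as $\partial_x\bar h$ stays bounded.

Let $\omega(t)$ be the norm $\|\partial_x\bar h\|_r$ computed over times up to $t$. It is continuous, and $\omega(0)\lesssim r^{-1/2}$. Let $\tau$ be the smaller of $TN^2$ and the first time at which $\omega=L^{1/2}r^{-1/2}$. Define $\varphi\coloneqq\partial_x\bar h$ up to time $\tau$, and extend it by
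\[
\varphi(\tau+s)\coloneqq6\varphi(\tau-s)-8\varphi(\tau-2s)+3\varphi(\tau-3s),\qquad s>0 .
\]
This extension is $C^2$ with $\|\varphi\|_r\lesssim\omega(\tau)$, so $\varphi\in\cB_r$. By causality $\hat\cE[\partial_x\bar h]=\hat\cE[\varphi]$ up to time $\tau$. On $(-\infty,\tau]$ we therefore have
\begin{equation}\label{eq:f}
\|\partial_x^kf\|_r\lesssim L^{1/8}r^{-3/2-k}\quad(k\leq5),\qquad|\cL\bar h-\hat\cE[\varphi]|\lesssim L^{1/8}r^{-3/2}\,\mathbf 1_{t\leq r^2}.
\end{equation}

\emph{The time $\tau$ equals $TN^2$.} By \eqref{eq:approx} and \eqref{eq:f}, $\bar h+\hat\Xi[\varphi]$ solves the equation of $\hat h$ on $[0,\tau]$, up to an error whose supremum norm has time integral $O(L^{1/8}r^{1/2})$. Lemma~\ref{lem:comp} and the bound on $\hat\Xi$ give
\begin{equation}\label{eq:close}
|\bar h-\hat h|\lesssim L^{1/8}r^{1/2}\qquad\text{on }[0,\tau].
\end{equation}
By \eqref{eq:osc}, the oscillation of $\bar h(t)$ over distances $r$ is thus $O(L^{1/4}r^{1/2})$ for all $t\leq\tau$, including negative times. Duhamel's formula started at time $t-r^2$, together with \eqref{eq:f}, yields
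\[
\|\partial_x^k\bar h(t)\|_\infty\lesssim L^{1/4}r^{1/2-k},\qquad1\leq k\leq5,\quad t\leq\tau .
\]
Time derivatives are obtained from $\partial_t\bar h=\partial_x^2\bar h+f$, and we find $\omega(\tau)\lesssim L^{1/4}r^{-1/2}$. For large $N$ this is smaller than $L^{1/2}r^{-1/2}$, so $\tau=TN^2$.

\emph{The original model.} We now add the other corrector to the same $\bar h$. By \eqref{eq:frame}, the function $h^c-mt$ solves $\cL u=\cV[\partial_xu]+\xi-m$. By \eqref{eq:approx}, so does $\bar h+\Xi[\varphi]$, up to an error of the same size as before and the additional error $\hat\cE[\varphi]-\cE[\varphi]$. The latter is at most $L^{-7/8}\delta^3$, and contributes $TL^{-7/8}\delta^{-1}$ over the time $TN^2$. Lemma~\ref{lem:comp} and \eqref{eq:close} give, on $[0,TN^2]$,
\begin{equation}\label{eq:final}
\delta\|h^c-mt-\hat h\|_\infty\leq\|\delta h(0,N\cdot)-\sh_0\|_\infty+O(L^{-7/8}).
\end{equation}
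The claim follows from Proposition~\ref{prop:quad}, with $v_N\coloneqq c-\hat c\prec\delta$ and $C_N\coloneqq\hat C_N+N^{3/2}m$.

Finally, the derivation of \eqref{eq:final} made no assumption on $h(0)$. If $\sh_0$ is only continuous, we apply it with a smooth uniform approximation of $\sh_0$. We conclude because the Hopf--Cole solution is continuous in probability as a function of its initial condition, by the estimates used in Proposition~\ref{prop:quad}.
\end{proof}

For the model of Hairer and Quastel the existence of the solution need not be assumed.

\begin{corollary}[Deterministic growth mechanisms]\label{cor:HQ}
Let $H(z,p)=F(p)$, where $\|F\|_{C^{2+\beta}[-R,R]}$ grows at most polynomially in $R$. Assume Conditions~\ref{cond}, and that $\partial_x\zeta$ is a.s.\ continuous. Then \eqref{eq:model} has a unique global solution for every $C^1$ initial condition, and Theorem~\ref{thm:main} applies with $a=\lim_N\frac12\E F''(\Psi)$.
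\end{corollary}
\begin{proof}
A local solution exists for as long as its slope is bounded. Comparing it with its spatial translates by Lemma~\ref{lem:comp} gives $\|\partial_xh(t)\|_\infty\leq\|\partial_xh(0)\|_\infty+\int_0^t\|\partial_x\zeta(s)\|_\infty\,\dif s$. The same lemma gives uniqueness.
\end{proof}

\begin{example}[An odd nonlinearity with a nonlinear limit]
A polynomial $F$ expands as $\sum_k\E[F^{(k)}(\Psi)]A_k/k!$ in the Appell polynomials $A_k$ of the law of $\Psi$, see e.g.\ \cite{AT87}. Thus $a_N$ is the coefficient of $A_2$, and it involves the higher cumulants of the noise. For $F(p)=p^5$ we get $a=10\,\E\Psi^3$. This vanishes for every Gaussian noise, and the limit is then the additive stochastic heat equation.

Take instead $\zeta=\phi*\mathsf N$, where $\mathsf N$ is a compensated Poisson process of unit intensity, and $\phi$ is smooth and compactly supported with $\int\phi=1$. By Remark~\ref{rem:plane},
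\[
\sigma=1,\qquad a=10\int_{\bR^2}(\partial_xP*\phi)^3 .
\]
Choose a test function $\phi_1$ with $\int(\partial_x\phi_1)^3\neq0$, and replace $\phi$ by $\phi+\lambda\cL\phi_1$. This leaves $\sigma$ unchanged and makes $a$ a cubic polynomial in $\lambda$. The single nonlinearity $p^5$ therefore produces the KPZ equation with every coupling constant.
\end{example}

\begin{example}[Intermediate disorder]
Let $F$ and $\zeta$ be as in Corollary~\ref{cor:HQ}, with $F(0)=F'(0)=0$. If $\cL u=F(\partial_xu)+\delta\zeta$, then $u/\delta$ solves \eqref{eq:model} with $H(z,p)=\delta^{-2}F(\delta p)$. This $H$ satisfies Conditions~\ref{cond} uniformly in $N$, and $a=\frac12F''(0)$ by \eqref{eq:Psi}. Theorem~\ref{thm:main} therefore also covers the weak noise regime.
\end{example}

\begin{remark}[Mixing in time is not enough]
Let $\chi_1,\chi_2$ be independent copies of a smooth centred stationary Gaussian process, independent of $\zeta$, whose covariance is compactly supported and has positive integral. The field
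\[
H(t,x,p)=\chi_1(t)\cos(2\pi x/N)+\chi_2(t)\sin(2\pi x/N)
\]
is stationary and has finite range of dependence in time. The equation is linear, and after rescaling it contains the terms $N\chi_i(N^2t)$, which converge to white noises in time. Its limit thus has an additional noise in the first Fourier modes. Some decorrelation in space is consequently needed in Conditions~\ref{cond}.
\end{remark}

\appendix
\section{Gaussian coupling}\label{app:coupling}

Here we couple the mollified noise with a Gaussian one. Any polynomial rate is sufficient, so we combine Stein's method for mixing fields, as in \cite{Bol82}, with Strassen's theorem.

\begin{lemma}\label{lem:coupling}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, $\mu=N^{-38/n}$, $|v|\leq1$, and let $S$ be given by \eqref{eq:k}. Then the environment can be coupled with a cylindrical Wiener process $W$ so that, with probability tending to $1$,
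\[
\max_{j\leq2}\sup_{[0,T]\times\bT}\big|\partial_x^j(S-\sigma_N\rho_\mu*W)\big|\leq\mu^3 .
\]
\end{lemma}
\begin{proof}
We write $\zeta$ for $\zeta^v$, and $C$ for absolute constants. We have
\[
\partial_x^jS(t,x)=N^{-3/2}\int_\Lambda\mathbf 1_{[0,N^2t]}(s)\,\rho_\mu^{(j)}(x-y/N)\,\zeta(s,y)\,\dif s\,\dif y .
\]
For $j\leq2$, the first part of Lemma~\ref{lem:avg} shows that the increments of this field are $\prec\mu^{-4}(|t-t'|^{1/2}+|x-x'|)$. By Kolmogorov's criterion its $\frac13$-H\"older seminorm is $\prec\mu^{-4}$, and the same holds for the Gaussian field. It therefore suffices to couple the values on a grid of mesh $\mu^{24}$ to within $2\mu^4$.

These values form a vector $X=\int\mathbf k\,\zeta$ of dimension $O(\mu^{-C})$. The kernel $\mathbf k$ is supported in a set of volume $TN^3$, and $|\mathbf k|\lesssim\mu^{-C}N^{-3/2}$. The corresponding Gaussian vector $X'$ has covariance $\Sigma\coloneqq\sigma_N^2\int\mathbf k\otimes\mathbf k$.

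Let $\ell\coloneqq N^{1/10}$, and let $X_z$ and $\tilde X_z$ be the contributions to $X$ from the discs of radii $\ell$ and $2\ell$ around $z$. Both are $O(\mu^{-C}N^{-3/2}\ell^2)$ in every $L^p$. Let $F$ be a vector field whose components have partial derivatives of order at most $2$ bounded by $1$. Taylor's formula gives
\[
\E[\zeta(z)F(X)]=\E[\zeta(z)F(X-X_z)]+\E[\nabla F(X-\tilde X_z)\,\zeta(z)X_z]+O(\mu^{-C}N^{-3}\ell^4).
\]
By mixing, the first term vanishes and the second factorises, up to superpolynomially small errors. We may then replace $\E\nabla F(X-\tilde X_z)$ by $\E\nabla F(X)$, within the error already displayed. The covariance of $\zeta$ decays rapidly, and $\|\mathbf k(\cdot+y)-\mathbf k\|_{L^1}\lesssim\mu^{-C}N^{1/2}\ell$ for $|y|\leq\ell$. Hence
\[
\int\mathbf k(z)\otimes\E[\zeta(z)X_z]\,\dif z=\Sigma+O(\mu^{-C}\ell/N).
\]
Integrating the expansion against $\mathbf k$, we conclude that
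\[
\big|\E[X\cdot F(X)]-\E[\Sigma:\nabla F(X)]\big|\lesssim\mu^{-C}N^{-1/2}.
\]
Take $X'$ independent of $X$ and differentiate $\E f(\sqrt sX+\sqrt{1-s}X')$ in $s\in(0,1)$. The last bound and Gaussian integration by parts give $|\E f(X)-\E f(X')|\lesssim\mu^{-C}N^{-1/2}\|f\|_{C^3}$.

Let $A$ be a closed set, with closed $\eta$-neighbourhood $A^\eta$ for the maximum norm, and take $\eta=\mu^4$. Mollifying $\mathbf 1_{A^\eta}$ at scale $\eta$ in each coordinate gives a function $f$ with $\mathbf 1_A\leq f\leq\mathbf 1_{A^{2\eta}}$ and $\|f\|_{C^3}\lesssim\mu^{-12}$. Thus
\[
\bP[X\in A]\leq\bP[X'\in A^{2\eta}]+O(\mu^{-C}N^{-1/2}),
\]
uniformly in $A$. By Strassen's theorem \cite{Str65}, this inequality implies that there is a coupling with $\bP[|X-X'|_\infty>2\eta]\lesssim\mu^{-C}N^{-1/2}$. The right hand side tends to zero when $n>76C$. Sampling the environment and $W$ from their conditional laws given $X$ and $X'$ completes the coupling.
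\end{proof}

\end{document}
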